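\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amsfonts}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\T{\mathbf{T}}
\def\C{\mathbf{C}}
\def\Ima{\mathrm{Im}\,}
\def\osc{\mathrm{osc}}
\def\supp{\mathrm{supp}\,}
\def\tr{\mathrm{tr}\,}
\newcommand{\stm}[2]{\par\vspace{.1in}\noindent{\bf #1} {\em #2}\par\vspace{.1in}}
\newcommand{\done}{\hfill$\Box$\par\vspace{.1in}}
\title{Fabry's gap theorem for arbitrary closed subsets of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a set $\Lambda$ of exponents and a closed subset $E$ of the unit circle, we determine exactly when every power series with exponents in $\Lambda$ and radius of convergence $1$ has a singularity on $E$. In particular, if $\Lambda$ has density $\Delta$ and is equidistributed in arithmetic progressions, then the total length of all arcs of regularity is at most $2\pi\Delta$.
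\end{abstract}

Let $\Lambda$ be an infinite set of non-negative integers, and $n(x,\Lambda)$ the number of its elements not exceeding $x$. P\'olya's {\em maximum density} \cite{P} is
$$\overline D(\Lambda)=\lim_{\rho\to0+}\limsup_{x\to\infty}
\frac{n((1+\rho)x,\Lambda)-n(x,\Lambda)}{\rho x}.$$
With $\liminf$ in place of $\limsup$ one obtains the {\em minimum density} $\underline D(\Lambda)$. Both coincide with the ordinary density $D(\Lambda)$ when it exists.

We identify $\T=\R/\Z$ with the unit circle by means of $e(t)=e^{2\pi it}$, and write $|E|$ for Lebesgue measure, so that $|\T|=1$. Our subject is the location of singularities of the series
\begin{equation}\label{ps}
f(z)=\sum_{m\in\Lambda}f_mz^m,\qquad\limsup_{m\to\infty}|f_m|^{1/m}=1.
\end{equation}

\stm{Theorem A.}{For a closed arc $E$ the following are equivalent:

(i) every series $(\ref{ps})$ has a singularity on $E$;

(ii) $\overline D(\Lambda)\leq|E|$.}

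That (ii) implies (i) is the gap theorem of Fabry and P\'olya \cite{Fabry,P,Bieber}; the converse is in \cite[IX B]{Koosis}. Finer densities, measured near the large coefficients, were introduced in \cite{Arak,E2}. Answering a question of Sokal, Eremenko \cite{E1} showed that $\overline D$ has to be replaced by $\underline D$ for the series which satisfy
\begin{equation}\label{reg}
\lim_{m\in P,\,m\to\infty}|f_m|^{1/m}=1,\qquad P=\{m:f_m\neq0\}.
\end{equation}

All these results bound the length of one arc of regularity. For a set of density $\Delta>0$ they produce about $1/\Delta$ singular points, and the function $1/(1-z^q)$ shows that there need be no more. So for several arcs the arithmetic of $\Lambda$ matters. Series that omit whole residue classes were studied by Mandelbrojt and Ostrowski, and this led to Chebotar\"ev's theorem on the minors of the Fourier matrix, see \cite{Bieber,SL}. We will show that residue classes are the only arithmetic structure that plays a role.

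Let $S\subset\Z$ be a set of period $q$, and $E\subset\T$. Consider the vectors $v_j=(e(sj/q))_{s\in S/q\Z}$, $j\in\Z/q\Z$, and put
$$U_E(t)=\mathrm{span}\,\{v_j:t+j/q\in E\},\qquad
r(S,E)=\frac1q\int_\T\dim U_E(t)\,dt.$$
Replacing $q$ by $lq$ replaces the integrand by $\sum_{i=1}^l\dim U_E(t+i/(lq))$, so $r(S,E)$ does not depend on the choice of the period.

\stm{Theorem 1.}{For a non-empty closed set $E\subset\T$ the following are equivalent:

a) every series $(\ref{ps})$ has a singularity on $E$;

b) $\overline D(\Lambda\cap S)\leq r(S,E)$ for every periodic set $S\subset\Z$.}

For an arc, Vandermonde's determinant gives $r(S,E)=\min\{D(S),|E|\}$, and we recover Theorem A. The rank of a submatrix of a unitary matrix is at least the sum of the squared moduli of its entries, so for every $E$
\begin{equation}\label{rank}
r(S,E)\geq D(S)|E|.
\end{equation}
Call $\Lambda$ {\em equidistributed with density} $\Delta$ if $D(\Lambda\cap(s+q\Z))=\Delta/q$ for all $s$ and $q$.

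\stm{Corollary 1.}{The supremum, over all series $(\ref{ps})$, of the measure of the set of regular points on $\T$ equals
$$\Delta^*=\sup_{s,q}\ q\,\overline D(\Lambda\cap(s+q\Z)).$$
Thus if $\Lambda$ is equidistributed with density $\Delta$, the singular points of $(\ref{ps})$ fill a set of measure at least $1-\Delta$, and this bound is sharp.}

To see this, note that $|E|\geq\Delta^*$ implies b), by (\ref{rank}) and the subadditivity of $\overline D$. In the other direction, $r(s+q\Z,E)=|E|/q$ when $E+1/q=E$, so b) fails for such $E$ if $|E|<q\overline D(\Lambda\cap(s+q\Z))$.

For example, if the exponents are the integers with an even number of prime factors, or those with an even sum of binary digits, then at least half of the circle is singular. Theorem A guarantees only a finite number of singular points here.

\stm{Corollary 2.}{If $\Lambda$ is equidistributed with density $\Delta$, then the system $\{e(mt)\}_{m\in\Lambda}$ is complete in $C(K)$ for every closed $K\subset\T$ with $|K|<\Delta$.}

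For if a measure $\mu$ on $K$ annihilates the system, then Corollary 1, applied to the complement of $\Lambda$, shows that the Taylor series of $\int(1-ze(t))^{-1}d\mu(t)$ has radius of convergence greater than $1$. So this function is holomorphic on the sphere, and $\mu=0$.

Particular sets of frequencies with universal sampling or completeness properties were constructed in \cite{OU,MM,BFLT}; the last paper also treats non-closed $K$. The point of Corollary 2 is that all equidistributed sets of integers will do.

Under condition (\ref{reg}) we obtain a statement of Skolem--Mahler--Lech type.

\stm{Theorem 2.}{Let a series $(\ref{ps})$ satisfy $(\ref{reg})$ and be regular on a non-empty closed set $E\subset\T$. Then there is a periodic set $S$ such that $P\setminus S$ is finite and
$$\underline D(P)>r(S,E)\geq D(S)|E|.$$}

For an arc this gives $\underline D(P)>|E|$, which is the gap theorem of \cite{E1}. If the singular set has measure zero, it says that the vanishing coefficients form finitely many arithmetic progressions, up to a set of arbitrarily small maximum density. We do not consider sign changes in this paper.

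Both theorems rest on an uncertainty principle. For a sequence $a=(a_n)_{n\in\Z}$ of at most polynomial growth, put $\hat a(t)=\sum a_ne(nt)$. The support of this distribution is the {\em spectrum} of $a$, while $\supp a=\{n:a_n\neq0\}$. We say that $a$ has {\em gap} $\gamma$ if its spectrum misses $(-\gamma,\gamma)$. The norm in $\ell^2$ is denoted by $\|\cdot\|$.

\stm{Theorem 3.}{For every $\gamma>0$ there exist an integer $Q\geq1$ and $\sigma>0$ with the following property. Let $\|a\|,\|b\|\leq1$, and let the distance between the spectra of $a$ and $b$ be at least $\gamma$. If $M>0$ and $|a_nb_n|\leq e^{-M}$ for all $n$, then
$$|a_nb_m|\leq e^{-\sigma M}\quad\mbox{whenever}\quad n\equiv m\ (\mathrm{mod}\ Q),\quad|n-m|\leq\sigma M.$$}

In particular, if two sequences in $\ell^2$ have disjoint spectra and disjoint supports, then a periodic set separates their supports. Our proof gives no explicit value of $Q$. We postpone it to the end.
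\vspace{.1in}

{\em Proof of Theorem 1.} b) $\longrightarrow$ a). Suppose that a series (\ref{ps}) is regular on $E$. Denote by $E_\delta$ the closed $\delta$-neighborhood of $E$ in $\T$; it is a finite union of arcs. Fix $\delta>0$ such that $f$ is regular on $E_{3\delta}$, and consider the polynomials
$$p_m(z)=4^{-m}\sum_n\binom{2m}{n}f_nz^n
=\frac1{2\pi i}\int_{|w|=2}f(z/w)\left(\frac{1+w}2\right)^{2m}\frac{dw}w.$$
For $z\in E_{3\delta}$ the integrand is holomorphic in $|w|>1$ and in a fixed disc about $w=1$. So the contour can be moved to a circle about $-1$ of radius less than $2$, and with some $\tau>0$ we have for large $m$
\begin{equation}\label{pm}
|p_m|\leq e^{-8\tau m}\ \mbox{ on }E_{3\delta},\qquad\|p_m\|_{L^2(\T)}\leq e^{o(m)}.
\end{equation}
For infinitely many $m$ we know that the middle coefficient of $p_m$ is not too small. The next two lemmas produce many such coefficients. The first is a quantitative form of the classical argument for Fabry's theorem, compare \cite{Bieber} and the prediction lemma in \cite{BSW}.

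\stm{Lemma 1.}{For $0<\gamma<1/2$ there is $\epsilon=\epsilon(\gamma)\in(0,1)$ with the following property. Let $c$ have gap $\gamma$, let $|c_n|\leq1+|n|$, and $L\geq1/\epsilon$. If $|c_n|\leq e^{-L}$ for all $n\in[1,L]$ with at most $\epsilon L$ exceptions, then $|c_0|\leq e^{-\epsilon L}$.}

{\em Proof.} Runge's theorem gives a polynomial $p$ with $p(0)=1$ and a number $\rho\in(0,1/2)$ such that $|p(e^\zeta)|\leq1/2$ in the $2\rho$-neighborhood of the segment $2\pi i[\gamma,1-\gamma]$. Fix $\eta>0$ so small that, for $l=[\eta L]$, the degree of $p^l$ is at most $L$ and the moduli of its coefficients add up to at most $e^{L/4}$. Let $y_1<\dots<y_m$ be the exceptions, and $H(x)=\prod(1+x/y_j)$. For $x\geq0$,
$$H(x)\leq(x+m)^m/m!\leq C^me^{\rho x/2}.$$
The polynomial $\varphi=\sum\varphi_nz^n=H(-z\,d/dz)p^l$ has $\varphi_0=1$, $\varphi_{y_j}=0$ and $\sum|\varphi_n|\leq C^me^{L/2}$. In the $\rho$-neighborhood of our segment, Cauchy's inequalities give
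$$|\varphi(e^\zeta)|\leq2^{-l}\int_0^\infty H(x/\rho)e^{-x}dx\leq2^{1-l}C^m.$$
Multiply $\varphi(e(-t))$ by a fixed smooth cut-off function and apply $\hat c$. We get $|\sum\varphi_nc_n|\leq C'C^m2^{-l}$. Thus $|c_0|\leq C^m(C'2^{-l}+e^{-L/2})$, which is at most $e^{-\epsilon L}$ if $\epsilon$ is small enough.\done

Given $\theta\in(0,1)$ and large $L$, put $d=[\theta L]$ and $R=e^{9/\theta}$, so that $R^d\geq e^{8L}$. Let $\Omega_L$ be the $d$-dimensional space of functions
$$\omega(z)=\Pi(z)\left(\frac{\sin(z/L)}{z/L}\right)^{2d},$$
where $\Pi$ is a polynomial of degree less than $d$. Their Fourier transforms, and hence the spectra of the sequences $\omega(n)$, lie in $[-\theta,\theta]$. If $|\omega|\leq1$ at $d$ integer points of $[-L,L]$, then $|\Pi|\leq4^d$ at these points, and Lagrange's formula gives $|\Pi(x)|\leq4^d(2|x|+2L)^{d-1}/(d-1)!$. Consequently
\begin{equation}\label{om}
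|\omega(x)|\leq e^{4L}\min\{1,L/|x|\}^d,\qquad x\in\R.
\end{equation}

We also need the following remark.
\vspace{.07in}

\noindent
$(*)$ {\em A $d$-dimensional space of sequences tending to zero contains a sequence $u$ with $|u_n|\leq1$ everywhere and $|u_n|=1$ at $d$ or more places.}
\vspace{.07in}

\noindent
Any extreme point of the unit ball of the sup-norm has this property. Otherwise we could add to it and subtract from it a small non-zero element that vanishes at the places of equality.

\stm{Lemma 2.}{Let $\theta\leq\epsilon=\epsilon(\gamma)$ and let $N$ be large. Suppose that $c$ has gap $\gamma$, $|c_n|\leq1$, $|c_0|>e^{-\epsilon N}$, and $e^{-N}|c_n|\leq V_n\leq1$. Then there is $\omega\in\Omega_N$ such that $|\omega(n)|V_n\leq1$ for all $n$, with equality at $d=[\theta N]$ or more points of $[-RN,RN]$. Moreover, $|\omega(x)|\leq e^{6N}\min\{1,N/|x|\}^d$ on $\R$.}

{\em Proof.} By Lemma 1, $V_n\geq e^{-2N}$ at $d$ points of $[1,N]$. So the sequences $\omega(n)V_n$ form a space of dimension $d$, to which we apply $(*)$. The bound on $\omega$ follows from (\ref{om}), and it excludes equality for $|n|>RN$.\done

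Choose $m=m_k\to\infty$ with $|f_m|=e^{o(m)}$. Define $c$ by $\hat c=p_m/\|p_m\|_{L^2}$ off $E_{3\delta}$ and $\hat c=0$ on $E_{3\delta}$. Then $\|c\|\leq1$, $|c_m|=e^{o(m)}$, and $|c_n|\leq e^{-7\tau m}$ for $n\notin\Lambda$. Put $\theta=\min\{\delta,\epsilon(\delta)\}$ and $N=m\min\{\tau,1/(2R)\}$. Apply Lemma 2 to the sequence $c_{m+n}e(nt_0)$, where $t_0\in E$, with $V_n=|c_{m+n}|$, and set $a_n=\omega(n-m)c_n$.

We suppress the index $k$, and call a quantity {\em small} if it is uniformly $O(e^{-\eta N})$ for some $\eta>0$. Then
\begin{equation}\label{hyp}
\|a\|\leq e^{o(N)},\quad\hat a\mbox{ is small on }E_{2\delta},\quad a\mbox{ is small off }\Lambda.
\end{equation}
In addition, $|a_n|=1$ at $[\theta N]$ points of $[m/2,3m/2]$.

We want to apply Theorem 3 to $a$ and a second sequence, which will be found by counting dimensions. For an interval $I$ of integers, $|I|$ is the number of its elements.

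\stm{Lemma 3.}{Let $F$ be a finite union of arcs, and $\eta>0$. There is $\eta'>0$ such that for every sufficiently long interval $I\subset\Z$ the inequality $\sup_F|\hat b|\leq e^{-\eta'|I|}\|b\|$ holds on a subspace of $\ell^2(I)$ of codimension at most $(|F|+\eta)|I|$.}

{\em Proof.} Put $l=[\eta|I|/3]$ and $L=|I|+l$. We require that $\hat b(j/L)=0$ whenever $j/L\in F_\rho$, where $\rho>0$ is so close to $0$ that the number of conditions is as stated. For $t_0\in F$, the trigonometric polynomial $\hat b(t)(1+e(t-t_0))^l2^{-l}$ has $L$ consecutive frequencies, and its modulus at all points $j/L$ is at most $\sqrt L\,\|b\|\cos^l\pi\rho$. Its coefficients obey the same bound, so $|\hat b(t_0)|\leq L^{3/2}\|b\|\cos^l\pi\rho$.\done

Let $F$ be a finite union of arcs and $S$ a set of period $q$. For $0\leq t<1/q$, select a basis of $U_F(t)$ among the vectors $v_j$ with $t+j/q\in F$, the selection being piecewise constant in $t$. The selected points $t+j/q$ form a finite union of arcs $F'\subset F$, and $|F'|=r(S,F)$. If $u$ has finite support contained in $S$, then $\hat u(t+j/q)$ is, for fixed $t$, a linear function of $v_j$. Therefore
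\begin{equation}\label{span}
\sup_F|\hat u|\leq C\sup_{F'}|\hat u|.
\end{equation}
When $r(S,F)=D(S)$, this holds with $\sup_\T$ on the left. Next, Parseval's identity gives
$\|b1_S\|^2=q^{-1}\int_0^{1/q}|\sum_j\hat b(t+j/q)\overline{v_j}|^2dt$.
As the selected vectors are independent,
\begin{equation}\label{indep}
\|b\|\leq C\|b1_S\|\quad\mbox{if }\hat b=0\mbox{ off }F'.
\end{equation}

Let $Q$ be the integer of Theorem 3 for $\gamma=\delta$. Consider any sequences $a=a^{(k)}$ and numbers $N=N_k\to\infty$ satisfying (\ref{hyp}). Passing to a subsequence, we may assume that for each residue $s$ modulo $Q$ the sets
$$\{(n/N,\min\{1,|a_n|^{1/N}\}):n\equiv s\}$$
converge, in the sense of Kuratowski, to a closed subset of $\R\times[0,1]$. Let $S_x$ be the union of those classes for which the limit set contains $(x,1)$. Thus each class in $S_x$ contains points $n_k$ with
\begin{equation}\label{large}
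n_k/N\to x,\qquad|a_{n_k}|=e^{o(N)}.
\end{equation}
On the other hand, if $I(x,\rho)=\{n:|n-xN|\leq\rho N\}$ and $\rho$ is close enough to $0$, then $a$ is small on $I(x,\rho)\setminus S_x$.

\stm{Lemma 4.}{For almost every $x$ such that $S_x\neq\emptyset$,
$$\liminf_{\rho\to0+}\liminf_{k\to\infty}\frac{\#\Lambda\cap S_x\cap I(x,\rho)}{2\rho N}\geq r(S_x,E_\delta)>r(S_x,E).$$}

{\em Proof.} Write $S=S_x$ and $r=r(S,E_\delta)$. We may assume that $x$ is a density point of the Borel set $X=\{x':S_{x'}=S\}$. Suppose that the left side is less than $r-3\eta$, where $\eta>0$. Then we can choose $\rho$ and a subsequence so that, with $I=I(x,\rho)$, the sequence $a$ is small on $I\setminus S$, and
$$\#\Lambda\cap S\cap I\leq(r-3\eta)|I|,\qquad|[x-\rho,x+\rho]\setminus X|<2\rho\eta.$$
Take $F=E_\delta$ and apply Lemma 3 to $\T\setminus F'$. We obtain a space of dimension at least $2\eta|I|$ of sequences $b\in\ell^2(I)$ that vanish on $\Lambda\cap S$, and for which $\hat b/\|b\|$ is small off $F'$. By (\ref{indep}), $\|b\|\leq2C\|b1_S\|$ on this space. Using $(*)$, choose $b$ in it so that $|b_m|\leq1$ on $S$, with equality at $2\eta|I|$ or more points of $S$. Then $\|b\|=O(\sqrt N)$, and $\sup_n|a_nb_n|$ is small.

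The limit points of the ratios $m/N$, where $m\in S$ and $|b_m|=1$, form a closed subset of $[x-\rho,x+\rho]$ of measure at least $4\rho\eta$. It meets $X$. By (\ref{large}), along a subsequence there are $n\equiv m$ modulo $Q$ such that $n-m=o(N)$ and $|a_nb_m|=e^{o(N)}$. Now replace $\hat a$ by zero on $E_{2\delta}$, and $\hat b$ by zero off $E_\delta$. These changes are small. Dividing the two sequences by their norms, we obtain a contradiction with Theorem 3, with $M$ a fixed positive multiple of $N$. This proves the first inequality.

Suppose that the second one fails. Then $U_E(t)=U_{E_\delta}(t)$ for almost all $t$. Since $U_E(t')\subset U_{E_\delta}(t)$ for $|t-t'|\leq\delta$, the space $U_E(t)$ is equal almost everywhere to a fixed space, and this space contains $U_E(t')$ for every $t'$. As $E\neq\emptyset$, it contains every $v_j$. Hence $r=D(S)$.

Take $n_k\in S$ as in (\ref{large}), and $\rho$ such that $a$ is small on $I(x,\rho)\setminus S$. Put $l=[\rho N/2]$ and $\chi_n=4^{-l}\binom{2l}{l+n-n_k}$. We have $|\hat\chi(t)|=\cos^{2l}\pi t$, so $\widehat{\chi a}$ is small on $E_\delta$. The same holds for $\hat u$, where $u=\chi a1_S$. By the remark after (\ref{span}), $\hat u$ is small on all of $\T$. But $|u_{n_k}|=e^{o(N)}$, a contradiction.\done

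For the sequences $a$ constructed above, the limit points of the ratios $n/N$ with $|a_n|=1$ show that $S_x\neq\emptyset$ on a subset of $(0,\infty)$ of positive measure. Lemma 4 then gives $\overline D(\Lambda\cap S_x)>r(S_x,E)$ for some $x$, so b) fails.
\vspace{.1in}

a) $\longrightarrow$ b). Let $\overline D(\Lambda\cap S)>r(S,E)$. As $E$ is closed, $r(S,E_\delta)\to r(S,E)$ when $\delta\to0$. So there are $\delta,\eta,\rho>0$ and disjoint intervals $I_k=(x_k,(1+\rho)x_k]\cap\Z$, $x_k\to\infty$, such that
$$\#\Lambda\cap S\cap I_k>(r(S,E_\delta)+\eta)|I_k|.$$
Take $F=E_\delta$, apply Lemma 3 to $F'$, and use (\ref{span}). This gives polynomials $g_k$ with exponents in $\Lambda\cap S\cap I_k$ and of norm $1$ in $L^2(\T)$, which are exponentially small in $x_k$ on $E_\delta$. Their degrees and their maxima on $\T$ are $O(x_k)$. Apply the Two Constants Theorem to $g_k$ inside the circle and to $z^{-\deg g_k}g_k$ outside. It shows that $g_k$ is exponentially small in a fixed complex neighborhood of $E$.

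Thus $f=\sum g_k$ is regular on $E$. Its coefficients are bounded by $1$, and each block contains one of modulus at least $|I_k|^{-1/2}$. So $f$ is of the form (\ref{ps}).\done

{\em Proof of Theorem 2.} Choose $\delta$ and $Q$ as in the first part of the preceding proof, and let $S$ be the union of the classes modulo $Q$ that contain infinitely many points of $P$. Take any $N=N_k\to\infty$, and define $a$ by $\hat a=\sum_{N\leq m\leq3N}p_m$. By (\ref{pm}), condition (\ref{hyp}) holds with $\Lambda=P$. Pass to a subsequence for which the sets $S_x$ are defined, and let $1<x<3$. Clearly $S_x\subset S$. Since $|a_n|\geq|f_n|/(2n+1)$ on $[N,3N]$, condition (\ref{reg}) implies that $P\cap I(x,\rho)\subset S_x$ for some $\rho>0$ and all large $k$.

Fix $t$, and suppose that a relation $\sum\xi_je(nj/Q)=0$, where the sum is over $j$ with $t+j/Q\in E_\delta$, holds for $n\in S_x$. The function $g(z)=\sum\xi_jf(e(j/Q)z)$ is regular at $e(t)$, and its coefficients $g_n$ vanish on the intervals $I(x,\rho)$.

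We use a theorem of P\'olya \cite[p.~703]{P2} in the same way as in \cite{E1}. It says that a series $\sum g_nz^n$ of radius $1$ is non-continuable if $|g_{m_k}|^{1/m_k}\to1$ and $g_n=0$ for $m_k<n\leq(1+\rho')m_k$, where $m_k\to\infty$ and $\rho'>0$. If $g$ were not a polynomial, then by (\ref{reg}) this theorem would apply to the last non-zero coefficients before the intervals $I(x,\rho)$. So $g$ is a polynomial, which means that our relation holds for all $n\in S$.

It follows that $r(S_x,E)=r(S,E)$ and $r(S_x,E_\delta)=r(S,E_\delta)>0$. In particular $S_x\neq\emptyset$. By Lemma 4, every weak limit of the measures that put mass $1/N$ at each point of $P/N$ has density at least $r(S,E_\delta)$ on $(1,3)$, and $r(S,E_\delta)>r(S,E)$. The sequence $N_k$ was arbitrary, so $\underline D(P)\geq r(S,E_\delta)$.\done

{\em Proof of Theorem 3.} We first treat stationary random sequences (Lemma 5). They will arise from a counterexample as limits of random translates, as in Furstenberg's correspondence principle \cite{Fur}. The difficulty is that the given sequences can have very different sizes at different places and in different residue classes. Lemmas 6 and 7 deal with this.

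Let $B\subset\Z$ be a set that has a density in every arithmetic progression. By the ergodic theorem, this holds almost surely for all random sets below. Put
$$\osc_Q(B)=\sup\{D(B\cap(S+h))-D(B\cap S):S\mbox{ periodic},\ h\in Q\Z\}.$$
If $\Sigma$ has period $Q$, and $B'\subset B$ also has densities in all progressions, then
\begin{equation}\label{osc}
\osc_Q(B\cap\Sigma)\leq\osc_Q(B),\qquad\osc_Q(B')\leq\osc_Q(B)+D(B\setminus B').
\end{equation}
The relative densities $g_j(n)$ of $B$ in $n+j!\Z$ form a bounded martingale with respect to the mean value of periodic functions. Hence
\begin{equation}\label{mart}
\osc_{j!}(B)\leq2\sup_{i>j}\,\mathrm{mean}\,|g_i-g_j|\to0,\qquad j\to\infty.
\end{equation}

The first half of the next proof adapts the idea of Szeg\H o's theorem on series with finitely many distinct coefficients, and of its version for stationary processes due to Borichev, Sodin and Weiss \cite{BSW}. In our case the values are arbitrary, and only the patterns of zeros are discrete.

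\stm{Lemma 5.}{Let $(\alpha,\beta)$ be a pair of random sequences with finite second moments, whose joint law is invariant and ergodic under the shift $T$ by $Q$. Suppose that $\alpha_n\beta_n=0$ for all $n$, and that $(\alpha_n\beta'_n)$ almost surely has gap $\gamma$ when $\beta'$ is an independent copy of $\beta$. Suppose also that for some $s$ each of $\alpha_s,\beta_s$ is non-zero with positive probability. Then almost surely $\osc_Q(\supp\beta)\geq\epsilon=\epsilon(\gamma)$.}

{\em Proof.} Denote the points of the probability space by $x,y$. Call $n$ {\em bad} for $x$ if $|\alpha_n(x)|$ or $|\beta_n(x)|$ belongs to $(0,1/K)$. If $K$ is large, the Borel--Cantelli lemma and the maximal ergodic theorem give a set $Y$ of positive measure on which $|\alpha_n|^2,|\beta_n|^2\leq K(1+|n|)$, and every interval $[-L,L]$, $L\geq1$, contains at most $\epsilon L/4$ bad points. Fix an integer $L_0\geq4/\epsilon$ such that $K(1+L)e^{-\epsilon L}<K^{-2}$ for $L\geq L_0$. Shrinking $Y$, we may assume that $\supp\beta\cap[-L_0,L_0]$ is the same for all points of $Y$.

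We claim that $c_n=\alpha_n(x)\beta_n(y)$ vanishes identically for almost all $(x,y)\in Y\times Y$. It vanishes on $[-L_0,L_0]$. Let $L>L_0$, and suppose that it has at most $\epsilon(L-1)/2$ non-zero terms with $|n|\leq L-1$. Then it has at most $\epsilon L$ with $|n|\leq L$. For $|m|\leq L$, apply Lemma 1 to $c_{m\pm n}/(K(1+L))$, taking the direction from $m$ towards $0$. We obtain
$$|c_m|\leq K(1+L)e^{-\epsilon L}<K^{-2},\qquad|m|\leq L.$$
So $c_m\neq0$ only if $m$ is bad for $x$ or for $y$, and there are at most $\epsilon L/2$ such $m$. By induction the displayed inequality holds for all $L>L_0$. Letting $L\to\infty$ proves the claim.

Let $\pi$ be the projection onto the Kronecker factor. This is a compact abelian group $G$ on which $T$ acts as the translation by an element $g_0$ whose multiples are dense. The $T\times T$-invariant functions are exactly the functions of $\pi y-\pi x$, see \cite[Ch.~4]{Fur}. Let $u_s$ and $u'_s$ be the conditional probabilities, given $\pi$, of the events $\alpha_s\neq0$ and $\beta_s\neq0$. By the ergodic theorem, for almost all $(x,y)$ the support of $\alpha(x)\beta(y)$ has density $\Phi(\pi y-\pi x)$, where
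$$\Phi(g)=\frac1Q\sum_{s=0}^{Q-1}\int_Gu_s(g')u'_s(g'+g)\,dg'.$$
This function is continuous, and by Lemma 1 it takes no values in $(0,\epsilon)$. The distribution of $\pi y-\pi x$ on $Y\times Y$ has a continuous density, positive at $0$, so our claim gives $\Phi(0)=0$. Thus $\{\Phi=0\}$ is a compact open neighborhood of $0$, and it contains an open subgroup $G^0$.

Let $G_s$ be the union of those cosets of $G^0$ on which $u_s$ is not almost everywhere zero. Since $\int_{G^0}\Phi=0$, we have $u'_s=0$ almost everywhere on $G_s$. So the periodic set
$$S=\{s+lQ:0\leq s<Q,\ \pi x+lg_0\in G_s\}$$
is almost surely disjoint from $B=\supp\beta(x)$. By the last assumption of the lemma, $\Phi\not\equiv0$, so $\Phi(jg_0)\geq\epsilon$ for some $j$. Then
$$D(B\cap(S+jQ))=\frac1Q\sum_s\int_{G_s}u'_s(g+jg_0)\,dg\geq\Phi(jg_0)\geq\epsilon.$$
This proves the lemma.\done

Let $\mathcal X(Q,\lambda)$ be the space of arrays $c(n,m)$, defined for $n\equiv m$ modulo $Q$, with three properties: $|c(n,m)|\leq e^{\lambda|n-m|}$; on each residue class the matrix $c$ has rank at most one; and each diagonal $(c(n,n+h))_{n\in\Z}$, $h\in Q\Z$, has gap $2\gamma$. This space is compact under pointwise convergence. Let $T$ shift both arguments by $Q$, and put
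$$B(c)=\{m:c(n,m)\neq0\mbox{ for some }n\}.$$

\stm{Lemma 6.}{Let $\mu$ be an ergodic $T$-invariant probability measure on $\mathcal X(Q,\lambda)$ such that almost surely $c\neq0$, and $c(n,n)=0$ for all $n$. Then almost surely $\osc_Q(B(c))\geq\epsilon(\gamma)$.}

{\em Proof.} We will construct a pair to which Lemma 5 applies.

1. {\em Weights.} The set $\Sigma$ of classes on which $c\not\equiv0$ is almost surely constant. Write $c(n,m)=a_nb_m$, with $a=b=0$ on the other classes. For $s\in\Sigma$ and all $n\in\Z$ put
$$w_s(n)=\sup_{m\equiv s}|b_m|e^{-\lambda|m-n|}.$$
This is finite and positive, $\log w_s$ is $\lambda$-Lipschitz, and
\begin{equation}\label{w}
|b_n|\leq w_s(n),\qquad|a_n|\leq1/w_s(n)\qquad\mbox{for }n\equiv s.
\end{equation}
The ratio $w_s(Q)/w_s(0)$ depends only on $c$. By the ergodic theorem, almost surely $\log w_s(n)=\nu_sn+o(|n|)$ as $n\to\pm\infty$, with constants $\nu_s$. Fix one such array $c$ which is also generic for $\mu$ in both directions.

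Let $\nu=\max\nu_s$. Multiply $a_n$ by $e^{\nu n}$, and both $b_n$ and $w_s(n)$ by $e^{-\nu n}$. This multiplies each diagonal of $c$ by a constant. So, doubling $\lambda$ and transporting $\mu$, we may assume that $\nu=0$; the listed properties of $w_s$ persist. Let $\Sigma_0$ consist of the classes with $\nu_s=0$.

2. {\em Multipliers.} Take $\theta=\gamma/2$ in the definition of $\Omega_L$, and let $L\to\infty$. Put $I=[-RL,RL]\cap\Z$ and $I'=I+L'$, where $L'\in Q\Z\cap[3RL,4RL]$. For $s\in\Sigma_0$ define Hermitian forms on $\Omega_L$:
$$A_s(\omega)=\sum_{n\in I}|\omega(n)|^2w_s(n)^{-2},\qquad
A'_s(\omega)=\sum_{n\in I}|\omega(n)|^2w_s(n+L')^2.$$
Each of them is within a factor $e^{o(L)}$ of $\sum_I|\omega|^2$. We take determinants with respect to this last form.

We are free to multiply $w_s$, and $b$ on the class $s$, by a number $\kappa_s>0$, dividing $a$ on this class by the same number. We choose these numbers by a device familiar from matrix scaling (compare \cite{Barthe}), namely so as to minimize
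$$\det\Big(\sum\kappa_s^{-2}A_s\Big)\det\Big(\sum\kappa_s^2A'_s\Big).$$
This expression is homogeneous of degree zero, and it equals $(e^{o(L)}\max\kappa_s/\min\kappa_s)^{2d}$ uniformly in $\kappa$. So the minimum is attained, and we can take $\kappa_s=e^{o(L)}$. After this rescaling put $A=\sum A_s$ and $A'=\sum A'_s$. Differentiation at the minimum gives $\tr A^{-1}A_s=\tr A'^{-1}A'_s$ for every $s$. These traces add up to $d$, so for some class $s_0$ both are at least $d/Q$. We pass to a subsequence on which $s_0$ is fixed, and write $w=w_{s_0}$.

Let $\omega_1,\dots,\omega_d$ be a basis which is orthonormal for $A$ and orthogonal for $A_{s_0}$. Then $\sum_i|\omega_i(n)/w(n)|^2\leq1$ on $I$. Averaging over the signs, we find $\omega=\sum\pm\omega_i$ such that
$$A(\omega)=d,\qquad\sum_I|\omega/w|^2\geq d/Q,\qquad\sum_I|\omega/w|^4\leq3d.$$
Therefore $|\omega|\geq pw$ at $p|I|$ or more points of $I$, where $p>0$ does not depend on $L$. In the same way we find a function $\omega'$ such that $\omega'(\cdot+L')\in\Omega_L$, $A'(\omega'(\cdot+L'))=d$, and $|\omega'|w\geq p$ at $p|I|$ or more points of $I'$. By (\ref{om}), the sequences $|\omega|$ and $|\omega'|$ are at most $e^{o(L)}$ everywhere, and at most $e^{-3L}$ off $I$ and $I'$ respectively.

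For $j\in\Z$, and $n$ in the classes of $\Sigma_0$, put
$$a^j_n=(\omega1_I)(n+j)\,a_n,\qquad b^j_n=(\omega'1_{I'})(n+j)\,b_n,$$
and let $a^j_n=b^j_n=0$ for other $n$. By (\ref{w}),
\begin{equation}\label{mom}
\|a^j\|^2,\ \|b^j\|^2\leq e^{2\lambda|j|}d.
\end{equation}
Fix $j,j'$, and let $h\in Q\Z\cap[RL,6RL]$. The sequence $\omega(n+j)\omega'(n+h+j')c(n,n+h)$ has gap $\gamma$, and uniformly in $n$ and $h$
\begin{equation}\label{appr}
\omega(n+j)\omega'(n+h+j')c(n,n+h)=a^j_nb^{j'}_{n+h}+o(1).
\end{equation}
Indeed, for $|n|\geq R'L$ with a large constant $R'$, the decay in (\ref{om}) outweighs the bound $e^{6\lambda RL}$ for $c$. For $|n|<R'L$ and $n\equiv s$, we have $|c(n,n+h)|\leq e^{\nu_sh+o(L)}$ by (\ref{w}). This disposes of the classes outside $\Sigma_0$, and of the terms with $n+j\notin I$ or $n+h+j'\notin I'$.

3. {\em Passage to the limit.} Shift the collection $(c,(a^j)_j)$ by a number $l$ uniformly distributed in $I\cap Q\Z$. Shift $(c,(b^j)_j)$ by an independent number $l'$ uniformly distributed in $I'\cap Q\Z$. By (\ref{mom}), along a subsequence the two laws converge to $T$-invariant laws $\mathbf P$ and $\mathbf P'$ of collections $(c,(\alpha^j)_j)$ and $(c,(\beta^j)_j)$. The second moments of $\alpha^j_n$ and $\beta^j_n$ are $O(e^{2\lambda|j|})$. Our fixed array was generic, so $c$ has law $\mu$ in both cases.

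Apply (\ref{appr}) with $h=l'-l$, and test it against the Fourier coefficients of a smooth function supported in $(-\gamma,\gamma)$, centered at $n=l$. By (\ref{mom}), the tails of the resulting series tend to zero in mean, uniformly in $L$. It follows that $\alpha^j\beta^{j'}$ has gap $\gamma$, almost surely with respect to $\mathbf P\times\mathbf P'$.

Next we check that the limits do not vanish on the class $s_0$. Choose $J$ so that, with $\mu$-probability greater than $1-p/2$, we have $|c(n,m)|>1/J$ for some $n\equiv m\equiv s_0$ in $[-J,J]$. With probability at least $p/2-o(1)$, the array shifted by $l$ has this property, and in addition $[l,l+Q)$ contains a point $n_1\in I$ with $|\omega(n_1)|\geq pw(n_1)$. Then by (\ref{w})
$$|\omega(n_1)a_{l+n}|\geq\frac{pw(n_1)}{Jw(l+m)}\geq\frac pJe^{-\lambda(J+Q)}.$$
The left side is the modulus of one of a fixed finite set of coordinates of the shifted collection. So some $\alpha^j_{s_0}$ is non-zero with positive probability; call this sequence $\alpha$. The same argument applies to the $\beta^j$.

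For congruent $n,n',m,m'$ we have
$$\alpha^{j-n}_nc(n',m)=\alpha^{j-n'}_{n'}c(n,m),\qquad
\beta^{j-m}_mc(n,m')=\beta^{j-m'}_{m'}c(n,m),$$
because these identities hold before the limit. The first, with $n=m$, shows that $\alpha=0$ on $B(c)$. The second shows that the union of the supports of the $\beta^j$ is the intersection of $B(c)$ with a set of period $Q$. Put $\beta=\sum\xi_j\beta^j$. By Fubini's theorem, for almost every choice of the constants $\xi_j\in(0,e^{-(\lambda+1)|j|})$, the support of $\beta$ is almost surely equal to this union.

Almost all ergodic components of the laws of $(c,\alpha)$ and $(c,\beta)$ have finite second moments and project onto $\mu$. For almost all pairs of components, the product of independent samples of $\alpha$ and $\beta$ has gap $\gamma$. Choose such a pair for which $\alpha_{s_0}$ and $\beta_{s_0}$ are not almost surely zero, and take an ergodic joining of the two components over their common factor $c$. Then $\alpha\beta=0$, so Lemma 5 applies. It remains to use the first inequality in (\ref{osc}).\done

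To obtain non-zero arrays in $\mathcal X(Q,\lambda)$, we need to know that the distant diagonals do not dominate the near ones. We use successive difference Wronskians; for their role in value distribution theory see \cite{HKT}. In the next lemma all functions depend on $k$, and the constants do not.

\stm{Lemma 7.}{Let $N=N_k\to\infty$, and let $\psi_1,\dots,\psi_J$ be entire functions with $|\psi_j(z)|\leq e^{C|z|}$. Fix $Q$, $R\geq1$ and $\eta>0$. After passing to a subsequence, there are a constant $\lambda_0>0$ and sets $Y_k$ of at most $\eta N$ integers with the following property. If $\phi_j$ are entire, $|\phi_j(z)|\leq e^{C'(N+|z|)}$, and $F_h(z)=\sum_j\phi_j(z)\psi_j(z+h)$, then for large $k$
$$|F_h(n)|\leq e^{\lambda_0|h|}\Big(1+\max_{0\leq i<J}\ \max_{|z-n|\leq|h|}|F_{iQ}(z)|\Big)$$
for all integers $n\in[-RN,RN]\setminus Y_k$ and all $h\in Q\Z$ with $0<|h|\leq N$.}

{\em Proof.} Call a function $W$ {\em negligible} if $N^{-1}\log\max_{|z|\leq KN}|W|\to-\infty$ for every $K$. Put
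$$\nabla_Wg(z)=g(z+Q)W(z)-g(z)W(z+Q).$$
If one of the $\psi_j$ is not negligible, call it $W_1$, and pass to a subsequence on which $\max_{|z|\leq KN}|W_1|\geq e^{-KN}$ for some $K$. Apply $\nabla_{W_1}$ to all the $\psi_j$. One of them becomes zero. Repeating this with the new functions, we obtain $W_1,\dots,W_\nu$, where $0\leq\nu\leq J$, such that all $\nabla_{W_\nu}\cdots\nabla_{W_1}\psi_j$ are negligible. Each $W=W_i$ satisfies the lower bound just stated, and $\log|W(z)|\leq O(1+|z|)$.

We claim that for some $\lambda_1$, and all $x\in[-2RN,2RN]$ outside a set of measure $\eta N$, each $W=W_i$ satisfies
\begin{equation}\label{good}
|W(x)|\geq e^{-\lambda_1N},\qquad|W(x+z)|\leq|W(x)|e^{\lambda_1|z|}\quad(z\in\C).
\end{equation}
Factor out the zeros $\zeta$ of $W$ in a disc whose radius is a large multiple of $N$. By Jensen's formula and the Borel--Carath\'eodory inequality, $W=\Pi e^g$, where $\Pi(z)=\prod((z-\zeta)/N)$ has degree $O(N)$, while $\mathrm{Re}\,g=O(N)$ and $g'=O(1)$ for $|z|\leq3RN$. Hence the integral of $|\log|W||$ over $[-2RN,2RN]$ is $O(N^2)$. This gives the first inequality and, after increasing $\lambda_1$, the second one for $|z|\geq N$.

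For $|z|<N$ it is enough to consider $\Pi$. Let $\Pi^*$ be obtained from it by reflecting the zeros in the upper half-plane into the lower one. Then
$$|\Pi(x+z)|\leq|\Pi^*(x+\mathrm{Re}\,z+i|z|)|\leq|\Pi(x)|e^{2|z|\mathcal N(x)},$$
where $\mathcal N(x)$ is the supremum of $|(\Pi^*)'/\Pi^*|$ over the angle $\{x+t+iy:|t|\leq y\}$. In the upper half-plane, $(\Pi^*)'/\Pi^*$ is the Cauchy integral of a positive measure on $\R$ of mass $\deg\Pi$. The weak type inequality for the non-tangential maximal function of a Cauchy integral \cite[Ch.~III]{Garnett} gives $|\{\mathcal N>\lambda\}|=O(N/\lambda)$. This proves (\ref{good}).

Let $Y_k$ consist of those $n\in[-RN,RN]$ for which $[n,n+1)$ lies in the exceptional set. For any other $n$ choose a non-exceptional $x\in[n,n+1)$, and divide each $W_i$ by $W_i(x)$. By (\ref{good}), the functions $\nabla_{W_\nu}\cdots\nabla_{W_1}\psi_j$ remain negligible, uniformly in $n$. Put $L=|h|$. Now $W_i(x)=1$ and $|W_i(x+z)|\leq e^{\lambda_1|z|}$, so the same factorization on the scale $L$ gives
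$$|\log|W_i(z)||\leq m(\Ima z)\quad\mbox{for }|z-x|\leq(J+3)L,$$
where
$$m(y)=C_1L+\sum_\zeta\log^+\frac L{|y-\Ima\zeta|},\qquad C_1\geq1,$$
and the sum has $O(L)$ terms. Thus $\int_{-L}^Lm(y)\,dy=O(L^2)$. The constants here do not depend on $k,n,h$.

Fix $z$ with $|z-n|\leq L$, and put
$$\Theta=e^{m(\Ima z)},\qquad\mathcal M(z)=1+\max_{0\leq i<J}|F_{iQ}(z)|.$$
Let $g_0(w)=\sum\phi_j(z)\psi_j(w)$ and $g_i=\nabla_{W_i}g_{i-1}$. Then $|g_i(z)|\leq(2\Theta)^i\mathcal M(z)$ for $i<\nu$. Let $M_i=\max_{|jQ|\leq L}|g_i(z+jQ)|$, so that $M_\nu\leq1$ for large $k$. Summing the identity
$$\frac{g_{i-1}}{W_i}(w+Q)-\frac{g_{i-1}}{W_i}(w)=\frac{g_i(w)}{W_i(w)W_i(w+Q)}$$
along the progression $z+Q\Z$, we obtain $M_{i-1}\leq\Theta^2|g_{i-1}(z)|+L\Theta^3M_i$. Therefore
$$\log|F_h(z)|\leq\log M_0\leq\log\mathcal M(z)+C_2m(\Ima z),$$
where $C_2$ depends only on $J$. The left side is subharmonic, and averaging over the disc $|z-n|\leq L$ proves the lemma.\done

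We can now finish the proof of Theorem 3. Suppose that it fails for the distance $3\gamma$, where we may assume that $\gamma<1/6$. Take a counterexample with $Q=k!$ and $\sigma=k^{-2}$. It must have $\sigma M\geq1$. Put $N=M/k\geq k$, translate both sequences, and replace $b$ by $\overline b$. We obtain
\begin{equation}\label{counter}
\sup_n|a_nb_n|\leq e^{-kN},\quad|a_0b_{h_k}|>e^{-N/k},\quad h_k\in k!\Z,\quad|h_k|\leq N/k.
\end{equation}
The sum of the spectra of $a$ and $b$ misses $(-3\gamma,3\gamma)$, so all sequences $(a_nb_{n+h})_n$ have gap $3\gamma$. Fix $\theta=\min\{\gamma,\epsilon(\gamma)\}$ and $R=e^{9/\theta}$.

Let $l$ be a random integer uniformly distributed in $[-RN,RN]$. Consider the array of ratios
$$u(m',m)=|b_{l+m'}/b_{l+m}|\in[0,\infty],$$
with the value $\infty$ when the denominator is zero. Along a subsequence, its law converges to a shift-invariant law. For the limit array define the random sets
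$$B_Q=\{m:u(m',m)<\infty\mbox{ for all }m'\equiv m\ (\mathrm{mod}\ Q)\}.$$
The sets $B_{j!}$ increase to a set $B$. The densities $D(B\setminus B_{j!})$ decrease and their expectations tend to zero. So by (\ref{osc}) and (\ref{mart}), $\osc_{j!}(B_{j!})\to0$ almost surely. We will reach a contradiction by proving that for every $Q$
\begin{equation}\label{goal}
\mathrm{Prob}\,\{\osc_Q(B_Q)\geq\epsilon(\gamma)\}\geq\theta/(5R).
\end{equation}

Fix $Q$. Divide $[0,1)$ into intervals of length at most $\gamma$. Let $I_1,\dots,I_J$ be those that meet the spectrum of $b$; we may assume that $J$ does not depend on $k$. Choose a point $t_j\in I_j$ of this spectrum, and put
$$\psi_j(z)=\int_{I_j}\hat b(t)e(-zt)\,dt.$$
Apply Lemma 7 to these functions with $\eta=\theta/2$, and set
$$\lambda=\lambda_0+7,\qquad V_n=\max_{h\in Q\Z}|a_nb_{n+h}|e^{-\lambda|h|}.$$
By (\ref{counter}), for large $k$ Lemma 2 applies to $V$ and the sequence $a_nb_{n+h_k}$. It gives $\omega\in\Omega_N$ such that $|\omega|\leq e^{6N}$ on $\R$, and
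\begin{equation}\label{flat}
|\omega(n)a_nb_{n+h}|\leq e^{\lambda|h|},\qquad n\in\Z,\quad h\in Q\Z.
\end{equation}
For at least $\theta N/2-1$ integers $n\in[-RN,RN]\setminus Y_k$, equality holds with some $h=h(n)$.

We show that these $h(n)$ are bounded independently of $k$. First, $|h(n)|\leq N$, because $\lambda>6$. Put
$$\phi_j(z)=\omega(z)e^{\pi iz}\int_{-t_j}^{1-t_j}\hat a(t)e(-zt)\,dt.$$
In the notation of Lemma 7, $F_h(n)=(-1)^n\omega(n)a_nb_{n+h}$. Only the points $t$ with $3\gamma\leq t+t_j\leq1-3\gamma$ contribute to the last integral, so $F_h$ has exponential type at most $\pi(1-2\gamma)$. By Cartwright's theorem \cite[Lecture 21]{Levin}, such a function satisfies $|F_h(z)|\leq C_\gamma e^{\pi|\Ima z|}\sup_n|F_h(n)|$. Combining this with (\ref{flat}) and Lemma 7, we get for $h=h(n)\neq0$
$$e^{\lambda|h|}\leq e^{\lambda_0|h|}\left(1+C_\gamma e^{\lambda JQ+\pi|h|}\right).$$
As $\lambda>\lambda_0+\pi$, this gives $|h(n)|\leq H$ with $H$ independent of $k$.

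The random array $c(n,m)=\omega(l+n)a_{l+n}b_{l+m}$ belongs to $\mathcal X(Q,\lambda)$. Pass to a further subsequence on which the joint law of $(u,c)$ converges. This does not change the limit law of $u$. The limit is shift-invariant, and $c(n,n)=0$ in it, because $e^{6N}e^{-kN}\to0$. The closed event $\max_{|h|\leq H}|c(0,h)|\geq1$ has probability at least $\theta/(5R)$. Applying Lemma 6 to the ergodic components under the shift by $Q$, we conclude that $\osc_Q(B(c))\geq\epsilon(\gamma)$ with probability at least $\theta/(5R)$.

Finally, whenever $c(n,m)\neq0$ and $m'\equiv m$, we have
$$u(m',m)=|c(n,m')/c(n,m)|,\qquad u(m,m')=|c(n,m)/c(n,m')|.$$
This is a closed condition on $(u,c)$, so it holds in the limit. It shows that $B(c)$ coincides with $B_Q$ on each class modulo $Q$ where $c\not\equiv0$. On the other classes $B(c)$ is empty. By (\ref{osc}), $\osc_Q(B_Q)\geq\osc_Q(B(c))$. This proves (\ref{goal}) and Theorem 3.\done

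\begin{thebibliography}{99}
\bibitem{Arak} N. U. Arakelyan and V. A. Martirosyan, Localization of singularities on the boundary of the circle of convergence, Izv. Akad. Nauk Armyan. SSR, Mat., 22 (1987) 3--21 (Russian).
\bibitem{Barthe} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, Invent. Math., 134 (1998) 335--361.
\bibitem{BFLT} S. Bertolini, E. Florit-Simon, L. Liehr and M. A. Taylor, Universal completeness of exponentials, preprint arXiv:2609.20805.
\bibitem{Bieber} L. Bieberbach, Analytische Fortsetzung, Springer, Berlin, 1955.
\bibitem{BSW} A. Borichev, M. Sodin and B. Weiss, Spectra of stationary processes on $\Z$, arXiv:1701.03407.
\bibitem{E1} A. Eremenko, A version of Fabry's theorem for power series with regularly varying coefficients, arXiv:0710.5894.
\bibitem{E2} A. Eremenko, Densities in Fabry's theorem, Illinois J. Math., 52 (2008) 1277--1290.
\bibitem{Fabry} E. Fabry, Sur les s\'eries de Taylor qui ont une infinit\'e de points singuliers, Acta Math., 22 (1898) 65--87.
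\bibitem{Fur} H. Furstenberg, Recurrence in ergodic theory and combinatorial number theory, Princeton Univ. Press, Princeton, 1981.
\bibitem{Garnett} J. Garnett, Bounded analytic functions, Academic Press, New York, 1981.
\bibitem{HKT} R. Halburd, R. Korhonen and K. Tohge, Holomorphic curves with shift-invariant hyperplane preimages, Trans. Amer. Math. Soc., 366 (2014) 4267--4298.
\bibitem{Koosis} P. Koosis, The logarithmic integral, vol. II, Cambridge Univ. Press, Cambridge, 1992.
\bibitem{Levin} B. Ya. Levin, Lectures on entire functions, AMS, Providence, RI, 1996.
\bibitem{MM} B. Matei and Y. Meyer, Simple quasicrystals are sets of stable sampling, Complex Var. Elliptic Equ., 55 (2010) 947--964.
\bibitem{OU} A. Olevskii and A. Ulanovskii, Universal sampling and interpolation of band-limited signals, Geom. Funct. Anal., 18 (2008) 1029--1052.
\bibitem{P2} G. P\'olya, \"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe, Math. Ann., 99 (1928) 687--706.
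\bibitem{P} G. P\'olya, Untersuchungen \"uber L\"ucken und Singularit\"aten von Potenzreihen, Math. Z., 29 (1929) 549--640.
\bibitem{SL} P. Stevenhagen and H. W. Lenstra, Jr., Chebotar\"ev and his density theorem, Math. Intelligencer, 18, no. 2 (1996) 26--37.
\end{thebibliography}
\end{document}
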